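\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\p}{\partial}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\cU}{\mathcal U}
\newcommand{\cT}{\mathcal T}
\newcommand{\norm}[1]{\|#1\|}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{rmk}[theorem]{Remark}

\title{Global Stability and Self-Similar Asymptotics\\ for the Poiseuille Flow in the Whole Plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the Poiseuille flow $(y^2,0)$ on $\R^2$ is globally asymptotically stable for the Navier--Stokes equations at every viscosity $\nu>0$: each vorticity perturbation in $L^2$, of any size, generates a unique global solution that tends to zero. Stability was previously known for perturbations of size $\nu^{7/3}$ in a weighted Sobolev space. We also determine the large time behaviour of every perturbation in $L^1$. It converges to its circulation times an explicit self-similar profile of height $t^{-5/2}$, length $t^2$ and width $t^{1/2}$. This profile is neither Gaussian nor integrable. For data in $L^2$ with a first moment, it is reached in a time polynomial in the Reynolds number.
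\end{abstract}

\section{Introduction}
This paper concerns the large time behaviour of the Navier--Stokes system
\begin{equation}
\p_tU+(U\cdot\nabla)U+\nabla P=\nu\Delta U,\qquad \nabla\cdot U=0,
\end{equation}
on the whole plane, with coordinates $z=(x,y)$. A parallel flow $(U_1(y),0)$ is a stationary solution exactly when $U_1$ is a polynomial of degree at most two. Up to symmetries and rescaling there are thus three such flows: the rest state, the Couette flow $(y,0)$ and the Poiseuille flow $(y^2,0)$. Near the first two, localized perturbations of arbitrary size are known to converge to a Gaussian \cite{GW,LZZ}. We solve the corresponding problem for the third.

Writing $U=(y^2,0)+u$, we find that the vorticity $\omega$ of the perturbation satisfies
\begin{equation}\label{NS}
\left\{\begin{aligned}
&\p_t\omega+y^2\p_x\omega-2u_2-\nu\Delta\omega=-u\cdot\nabla\omega,\\
&\p_xu_2-\p_yu_1=\omega,\qquad \nabla\cdot u=0,\qquad u\to0\ \text{ as }|z|\to\infty .
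\end{aligned}\right.
\end{equation}
The nonlocal term $2u_2$ has no counterpart near the other two flows. It destroys the maximum principle and the $L^1$ bound for the vorticity, and it does not become negligible as $t\to\infty$. We first describe the linear problem and then state the nonlinear results.

\subsection{Linear decay and the self-similar profile}
Let $\mathcal L_\nu=-y^2\p_x+2\p_x\Delta^{-1}+\nu\Delta$. A vorticity in $L^2(\R^2)$ does not in general define a velocity field, because the Biot--Savart integral may diverge at infinity. The Poiseuille flow removes this obstruction instantly.

\begin{theorem}\label{thm:lin}
Let $\nu>0$, $g\in L^2(\R^2)$ and $\frac43<q<\infty$. For almost every $t$, the velocity $u(t)=(-\p_y,\p_x)\Delta^{-1}e^{t\mathcal L_\nu}g$ has an integrable Fourier transform, and
\[
\norm{u}_{L^q(0,\infty;L^\infty)}\le C_q\,\nu^{-\frac1{3q}}\norm g_{L^2}.
\]
\end{theorem}

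The proof starts from a hypocoercive functional whose terms are weighted by powers of $t$. The underlying identities are due to Coti Zelati, Elgindi and Widmayer \cite{CZEW}. The time-weighted functional was introduced for the Poiseuille flow on $\T\times\R$ by Del Zotto \cite{DZ}, following Wei and Zhang \cite{WZ}; see also H\'erau \cite{He}. On $\R^2$ the functional alone misses Theorem~\ref{thm:lin} by a logarithmic divergence at low streamwise frequencies. We remove the divergence by combining it with a Morawetz estimate, in the manner of Lin and Strauss \cite{LS}, in the vertical Fourier variable. The Schr\"odinger structure in that variable was also used by N.~Zhang \cite{Zh}, who obtained a time-integrated velocity bound on $\T\times\R$ from a different, bounded multiplier.

We now define the profile. For $k\ne0$ put $\theta=2\sqrt{ik}$ and
\begin{equation}\label{F}
\widehat F(k,\eta)=\frac1{\sqrt{\cosh\theta}}\left[e^{-\eta^2\frac{\tanh\theta}{\theta}}-\int_0^1e^{-\eta^2\frac{r^2\tanh\theta+(1-r^2)\coth\theta}{\theta}}\dd r\right],
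\qquad \widehat V=\frac{i\widehat F}{\eta}.
\end{equation}
The expression is even in $\theta$, and $\sqrt{\cosh\theta}$ is the branch that is continuous in $k$ and equals $1$ at $k=0$. We show in Section~\ref{sec:profile} that $F$ and $V$ are real, continuous and bounded, and that $F\in L^2\setminus L^1$. The first term in \eqref{F} is the kernel of the passive scalar operator $\p_t+y^2\p_x-\p_y^2$. The second is produced by the nonlocal term. Set
\[
\Gamma_\nu(t,z)=\frac1{\nu^{3/2}t^{5/2}}F\Big(\frac x{\nu t^2},\frac y{\sqrt{\nu t}}\Big),\qquad
v_\nu(t,z)=\frac1{\nu t^2}\Big(V\Big(\frac x{\nu t^2},\frac y{\sqrt{\nu t}}\Big),\,0\Big).
\]

\subsection{Nonlinear stability and convergence to the profile}
By a \emph{solution} on a compact time interval $I$ we mean a distributional solution of \eqref{NS} with
\[
\omega\in C(I;L^2),\qquad \nabla\omega\in L^2(I;L^2),\qquad u\in L^2(I;C_0(\R^2)).
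\]

\begin{theorem}\label{thm:glob}
For every $\nu>0$ and every $\omega_0\in L^2(\R^2)$, system \eqref{NS} has a unique global solution with $\omega(0)=\omega_0$. The norm $\norm{\omega(t)}_{L^2}$ is nonincreasing and tends to $0$ as $t\to\infty$. Moreover, for $\frac43<q<\infty$,
\[
\norm u_{L^q(0,\infty;L^\infty)}\le C_q\,\nu^{-\frac1{3q}}\norm{\omega_0}_{L^2}\big(1+\nu^{-\frac23}\norm{\omega_0}_{L^2}\big)^2 .
\]
\end{theorem}

For data in $L^1$ we use mild solutions in a class of Kato type, specified in Proposition~\ref{prop:L1}. They are solutions in the above sense for $t>0$, and they coincide with those of Theorem~\ref{thm:glob} when $\omega_0\in L^1\cap L^2$.

\begin{theorem}\label{thm:asy}
Let $\nu>0$, $\omega_0\in L^1(\R^2)$ and $M=\int\omega_0$. Then \eqref{NS} has a unique global mild solution, and
\[
\mathcal E(t):=\sup_{2\le p\le\infty}(\nu^{\frac32}t^{\frac52})^{1-\frac1p}\norm{\omega(t)-M\Gamma_\nu(t)}_{L^p}+\nu t^2\norm{u(t)-Mv_\nu(t)}_{L^\infty}
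\]
tends to $0$ as $t\to\infty$. There are absolute constants $C,N$ such that, if
\[
A:=\nu^{-1}\norm{\omega_0}_{L^1}+\nu^{-\frac43}\norm{\,|z|\,\omega_0}_{L^1}+\nu^{-\frac23}\norm{\omega_0}_{L^2}<\infty,
\]
then
\[
\mathcal E(t)\le C\nu(1+A)^N(\nu^{\frac13}t)^{-\frac14}\qquad\text{for all }t\ge C\nu^{-\frac13}(1+A)^N .
\]
\end{theorem}

In particular, when $M\neq0$ the norms $\norm\omega_{L^2}$, $\norm\omega_{L^\infty}$ and $\norm u_{L^\infty}$ decay exactly like $t^{-5/4}$, $t^{-5/2}$ and $t^{-2}$. We do not claim that the exponents $N$ and $\frac14$ in the error bound are optimal.

The closest earlier result on \eqref{NS} in the plane is due to Z.~Li \cite{Li}. He proved stability for data of size at most $\delta\nu^{7/3}$ in an anisotropic norm that involves $\omega_0$, $\nabla\omega_0$, $y\omega_0$ and the velocity. Theorem~\ref{thm:glob} needs no smallness, no weight and no derivative. To our knowledge, no asymptotic profile was known for this problem, even for the linearized equation. The results of \cite{CZEW,DZ,Zh} concern small data on $\T\times\R$, where the streamwise frequency is discrete and the nonzero modes decay exponentially.

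For the rest state, Gallay and Wayne \cite{GW} proved that every integrable vorticity converges to a Lamb--Oseen vortex. For the Couette flow on $\R^2$, small data were studied in \cite{AB,LLZ}. Liu, Zhang and Zhao \cite{LZZ} then proved convergence to a Gaussian for large data in weighted $L^2$ spaces, in a time polynomial in the Reynolds number, and left general $L^1$ data open. The half plane is treated in \cite{LMZ}. The arguments of \cite{GW,LZZ} use the transport-diffusion structure of the vorticity equation, which \eqref{NS} lacks.

The only a priori bound we use is the enstrophy balance. As in \cite{DZ}, we estimate $u\cdot\nabla\omega$ in $L^1_tL^2$ by $\norm u_{L^2_tL^\infty}\norm{\nabla\omega}_{L^2_tL^2}$. Whatever the size of the data, the time axis splits into finitely many intervals on which the second factor is small, and on each of them Theorem~\ref{thm:lin} controls the first. The range $q<2$ in that theorem then makes the drift $u$ negligible at large times.

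\paragraph{Structure of the paper}
Section~\ref{sec:hypo} contains the hypocoercivity estimates. Theorem~\ref{thm:lin} is proved in Section~\ref{sec:vel}, and the profile is studied in Section~\ref{sec:profile}. Sections~\ref{sec:glob} and~\ref{sec:asy} prove Theorems~\ref{thm:glob} and~\ref{thm:asy}.

\paragraph{Notation}
If $\omega$ solves \eqref{NS}, then $\nu^{-1/3}\omega(\nu^{-1/3}t,\nu^{1/3}z)$ solves it with viscosity $1$. All three theorems are consistent with this change of variables, so \emph{from now on $\nu=1$}. We write $\widehat f(\xi)=\int fe^{-i\xi\cdot z}\dd z$ with $\xi=(k,\eta)$, and
\[
\rho=|\xi|,\qquad w=\widehat\omega,\qquad \widehat u=i(\eta,-k)\rho^{-2}w,\qquad \lambda=|k|^{1/2}+k^2 .
\]
At fixed $k$, the norm of $L^2(\R_\eta)$ is $\norm\cdot$ and a prime denotes $\p_\eta$. We set $Y_r=L^r_kL^2_\eta$. The symbol $\lesssim$ and the constants $c,C>0$ may depend on Lebesgue exponents, but not on $k$, $t$ or the data.

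\section{Hypocoercivity Estimates}\label{sec:hypo}
In Fourier variables the linearized equation reads
\begin{equation}\label{lin}
\p_tw=-ikHw-\rho^2w,\qquad H=-\p_\eta^2+2\rho^{-2}.
\end{equation}
Fix $k\ne0$. The generator is a complex harmonic oscillator plus a potential that is bounded together with all its derivatives. It therefore generates a contraction semigroup $S_k(t)$ on $L^2(\R)$ that preserves the Schwartz class (see \cite{Ho} for the oscillator), and $S_k(t)^*=S_{-k}(t)$. We compute with Schwartz data $w_0$ and conclude by density. Conjugation exchanges $k$ and $-k$, so we take $k>0$ in the computations.

For a real function $b(\eta)$ define
\[
J_b=\Im\int b\,\overline w\,w'\dd\eta,\qquad h=\langle Hw,w\rangle=\norm{w'}^2+2\norm{\rho^{-1}w}^2 .
\]
With $\delta=\frac1{20}$, let
\[
\Phi(t)=\norm w^2+\delta^2t\norm{\rho w}^2-\delta^3t^2kJ_\eta+\delta^4t^3k^2h .
\]
This is the functional of \cite{DZ}, up to the choice of constants. We include the proof of the next theorem because we need it uniformly as $k\to0$, and with the dissipation term $\norm{\rho w'}^2$.

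\begin{theorem}\label{thm:Phi}
For all $t\ge0$,
\[
\Phi\ge\norm w^2+\tfrac12\delta^2t\norm{\rho w}^2+\tfrac12\delta^4t^3k^2h,\qquad
\frac{\dd\Phi}{\dd t}\le-\norm{\rho w}^2-\delta^4t^3k^2\big(\norm{\rho w'}^2+\norm w^2\big).
\]
\end{theorem}

We first draw the consequences for the semigroup.

\begin{theorem}\label{thm:Sk}
For $k\ne0$ and $t>0$ we have $\norm{S_k(t)f}\le e^{-k^2t}\norm f$, and
\begin{gather}
\norm{S_k(t)f}+t^{\frac12}\norm{\rho S_k(t)f}+|k|t^{\frac32}\norm{\rho^{-1}S_k(t)f}\lesssim e^{-c\lambda t}\norm f,\label{S1}\\
\norm{S_k(t)f}\lesssim e^{-c\lambda t}\norm{(1+t\rho^2)^{-\frac12}f},\label{S2}\\
\begin{split}
\norm{S_k(t)f}_{L^1}&\lesssim t^{-\frac14}e^{-c\lambda t}\norm f,\\
\norm{\rho^{-1}S_k(t)f}_{L^1}&\lesssim|k|^{-\frac12}\min(1,t^{-\frac34})\,e^{-c\lambda t}\norm f .
\end{split}\label{S3}
\end{gather}
By \eqref{S2}, $S_k(t)$ extends to all $f$ with $f/\rho\in L^2$, and in particular to bounded $f$.
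\end{theorem}

\begin{proof}
The first bound follows from $\frac{\dd}{\dd t}\norm w^2=-2\norm{\rho w}^2$. Since $\norm w$ decreases, integrating $\dd\Phi/\dd t$ gives $k^2t^4\norm{w(t)}^2\lesssim\norm{w_0}^2$. Hence $S_k(C|k|^{-1/2})$ has norm at most $\frac12$, and iteration gives decay at rate $c|k|^{1/2}$. Together with the first bound, this gives the rate $c\lambda$. Now \eqref{S1} follows from $\Phi(t)\le\norm{w_0}^2$ and $S_k(t)=S_k(t/2)^2$, and \eqref{S2} follows by duality. For \eqref{S3} we use $\norm g_{L^1}^2\lesssim\norm g\norm{\eta g}$ and $\norm{\rho^{-1}}^2=\pi/|k|$.
\end{proof}

The following identities are the Fourier form of those in \cite{CZEW}, with a general multiplier $b$ in the last one.

\begin{prop}\label{prop:id}
Solutions of \eqref{lin} satisfy
\begin{gather*}
\tfrac{\dd}{\dd t}\norm{\rho w}^2=-2\norm{\rho^2w}^2+4kJ_\eta,\qquad
\tfrac{\dd}{\dd t}h=-2\norm{\rho w'}^2-2\norm w^2,\\
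\tfrac{\dd}{\dd t}J_b=k\int\Big[2b'|w'|^2+\Big(\frac{4b\eta}{\rho^4}-\frac{b'''}2\Big)|w|^2\Big]\dd\eta-2\Im\int b\rho^2\,\overline w\,w'\dd\eta
\end{gather*}
for every smooth real $b$ whose derivatives grow at most polynomially.
\end{prop}

\begin{proof}
Put $j=\Im(\overline ww')$. The flow $\p_tw=-ikHw$ conserves $h$ and satisfies
\[
\p_t|w|^2=-2kj',\qquad \p_tj=k\big[\tfrac12(|w|^2)'''-2(|w'|^2)'+4\eta\rho^{-4}|w|^2\big].
\]
The flow $\p_tw=-\rho^2w$ satisfies $\p_t|w|^2=-2\rho^2|w|^2$ and $\p_tj=-2\rho^2j$. Its contribution to $\dd h/\dd t$ is
\[
-2\Re\langle Hw,\rho^2w\rangle=-2\big(\norm{\rho w'}^2-\norm w^2+2\norm w^2\big).
\]
Add the two contributions and integrate by parts.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Phi}]
Since $|J_\eta|\le\norm{\rho w}h^{1/2}$, Young's inequality gives the lower bound. Next, $(\eta\rho^{-2})'=\rho^{-2}-2\eta^2\rho^{-4}$, so
\[
\norm{\rho^{-1}w}^2=2\norm{\eta\rho^{-2}w}^2-2\Re\int\eta\rho^{-2}\,\overline ww'\dd\eta\le3\norm{\eta\rho^{-2}w}^2+\norm{w'}^2 .
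\]
Thus $2\norm{w'}^2+4\norm{\eta\rho^{-2}w}^2\ge\frac23h$, and Proposition~\ref{prop:id} with $b=\eta$ yields
\[
\tfrac{\dd}{\dd t}J_\eta\ge\tfrac23kh-2\norm{\rho^2w}\norm{\rho w'} .
\]
Consequently
\begin{align*}
\frac{\dd\Phi}{\dd t}\le{}&-(2-\delta^2)\norm{\rho w}^2-2\delta^2t\norm{\rho^2w}^2-(\tfrac23-3\delta)\delta^3t^2k^2h-2\delta^4t^3k^2\big(\norm{\rho w'}^2+\norm w^2\big)\\
&+4\delta^2tk|J_\eta|+2\delta^3t^2k\norm{\rho^2w}\norm{\rho w'} .
\end{align*}
The two terms on the last line are bounded, respectively, by
\[
\tfrac12\norm{\rho w}^2+8\delta^4t^2k^2h\qquad\text{and}\qquad\delta^2t\norm{\rho^2w}^2+\delta^4t^3k^2\norm{\rho w'}^2 .
\]
Since $11\delta<\frac23$, the theorem follows.
\end{proof}

\section{Space-Time Estimates for the Velocity}\label{sec:vel}
Let $S(t)$ act on functions of $\xi$ by applying $S_k(t)$ for each $k\neq0$. For $w_0\in L^2(\R^2)$ and a forcing term $f$, consider
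\begin{equation}\label{duh}
w(t)=S(t)w_0+\int_0^tS(t-s)f(s)\dd s .
\end{equation}
If $f\in L^1_tL^2$ or $f/\rho\in L^2_tL^2$, approximation by smooth data gives $w\in C_tL^2$, $\rho w\in L^2_tL^2$ and
\begin{equation}\label{energy}
\norm{w(t)}_{L^2}^2+2\int_0^t\norm{\rho w}_{L^2}^2\dd s=\norm{w_0}_{L^2}^2+2\Re\int_0^t\langle f,w\rangle\dd s .
\end{equation}
The next lemma contains Theorem~\ref{thm:lin}, because $|\widehat u|=|w|/\rho$.

\begin{lemma}\label{lem:ST}
For $\frac43<q<\infty$, the function \eqref{duh} satisfies, on any interval $(0,T)$,
\[
\norm{\rho w}_{L^2_tL^2}+\norm{w/\rho}_{L^q_tL^1}+\norm{w/\rho}_{L^{9/4}_tL^{10/9}_kL^1_\eta}\lesssim\norm{w_0}_{L^2}+\norm f_{L^1_tL^2}.
\]
\end{lemma}

\begin{proof}
By Minkowski's inequality we may assume $f=0$. The first term is then given by \eqref{energy}. For the others we fix $k>0$.

\emph{Step 1: a Morawetz estimate.} Take $b=\eta/\rho$ in Proposition~\ref{prop:id}. Then $b'=k^2\rho^{-3}\ge0$ and $b'''=k^2(12\eta^2-3k^2)\rho^{-7}$, so
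\[
\frac{4b\eta}{\rho^4}-\frac{b'''}2=\frac{4\eta^4-2k^2\eta^2+\frac32k^4}{\rho^7}\ge\frac1{2\rho^3}.
\]
The inequality holds because $\frac72\eta^4-3k^2\eta^2+k^4\ge0$. Since $|b|\le1$, integration over $[\tau,2\tau]$ gives
\[
\frac k2\int_\tau^{2\tau}\norm{\rho^{-3/2}w}^2\dd t\le2\sup_{[\tau,2\tau]}\norm w\norm{w'}+2\int_\tau^{2\tau}\norm{\rho w}\norm{\rho w'}\dd t .
\]
By Theorem~\ref{thm:Phi} and the Cauchy--Schwarz inequality, the right side is at most $Ck^{-1}\tau^{-3/2}\norm{w_0}^2$. The same argument started at time $\tau/2$, combined with \eqref{S1}, gives
\begin{equation}\label{mor}
\int_\tau^{2\tau}\norm{\rho^{-3/2}w}^2\dd t\lesssim k^{-2}\tau^{-3/2}e^{-c\lambda\tau}\norm{w_0}^2 .
\end{equation}

\emph{Step 2: fixed frequency.} Let $a(t)=\norm{w(t)/\rho}_{L^1_\eta}$. Splitting the integral at $\rho=L$ gives $a\lesssim L\norm{\rho^{-3/2}w}+L^{-1/2}\norm w$. Optimizing in $L$, we get $a^6\lesssim\norm{\rho^{-3/2}w}^2\norm w^4$. By \eqref{mor} and H\"older's inequality, for $1\le q\le6$,
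\[
\norm a_{L^q(\tau,2\tau)}\lesssim k^{-\frac13}\tau^{\frac1q-\frac5{12}}e^{-c\lambda\tau}\norm{w_0}.
\]
For $k\le1$ and $q<\frac{12}5$ we sum this over dyadic $\tau$. For $k\le1$ and $q\ge\frac{12}5$ we interpolate the case $q=2$ with the bound $a\lesssim k^{-1/2}\norm{w_0}$. For $k\ge1$ we use $a\lesssim k^{-1/2}e^{-k^2t}\norm{w_0}$. The result is $\norm a_{L^q(0,\infty)}\lesssim m_q(k)\norm{w_0}$, where
\[
m_q(k)=\begin{cases}|k|^{-\frac18-\frac1{2q}},&|k|\le1,\ q<\frac{12}5,\\ |k|^{-\frac12+\frac1{4q}},&|k|\le1,\ q\ge\frac{12}5,\\ |k|^{-\frac12-\frac2q},&|k|>1.\end{cases}
\]

\emph{Step 3: integration in $k$.} We have $m_q\in L^2(\R)$ for $\frac43<q<\infty$, and $m_{9/4}\in L^{5/2}(\R)$. The inequalities of Minkowski and H\"older finish the proof.
\end{proof}

\begin{rmk}
The pointwise bound \eqref{S3} only gives $m_q=|k|^{-1/2}$ near $k=0$, which just fails to be square integrable. The gain comes from \eqref{mor}.
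\end{rmk}

We shall measure the vorticity in $L^2$, the vorticity in $L^\infty$ and the velocity in $L^\infty$ by the following three norms, with associated exponents $\sigma_j,r_j,\mu_j$:
\[
\begin{array}{c|c|ccc}
j&\norm f_{Z_j}&\sigma_j&r_j&\mu_j\\\hline
1&\norm f_{L^2(\R^2)}&5/4&2&0\\
2&\norm f_{L^1(\R^2)}&5/2&1&1/4\\
3&\norm{f/\rho}_{L^1(\R^2)}&2&8/3&1/16
\end{array}
\]

\begin{lemma}\label{lem:Y}
For $t>0$, $1\le p\le r\le\infty$ and $j=1,2,3$,
\begin{gather}
\norm{S(t)f}_{Y_p}\lesssim t^{-2(\frac1p-\frac1r)}\norm f_{Y_r},\label{Y1}\\
\norm{S(t)(\rho f)}_{Y_r}\lesssim t^{-\frac12}\norm f_{Y_r},\qquad\norm{S(t)f}_{Y_\infty}\lesssim t^{-\frac14}\norm f_{L^\infty},\label{Y2}\\
\norm{S(t)f}_{Z_j}\lesssim t^{\frac14-\sigma_j}\norm f_{Y_\infty},\qquad\norm{S(t)f}_{Z_j}\lesssim t^{-\mu_j}\norm f_{Y_{r_j}},\label{Y3}\\
\norm{S(t)f}_{Z_1}+\norm{S(t)f}_{Z_3}\lesssim t^{-\frac14}\norm f_{Y_\infty}.\label{Y4}
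\end{gather}
\end{lemma}

\begin{proof}
Estimate \eqref{Y2} follows from \eqref{S2}. For the others, apply H\"older's inequality in $k$ to \eqref{S1} and \eqref{S3}. For \eqref{Y1} and the first part of \eqref{Y3}, keep the factor $e^{-c|k|^{1/2}t}$, and also $t^{-3/4}$ when $j=3$. For the remaining bounds, keep the factor $e^{-ck^2t}$. For instance, $\norm{\,|k|^{-1/2}e^{-ck^2t}}_{L^{8/5}}=Ct^{-1/16}$.
\end{proof}

\section{The Self-Similar Profile}\label{sec:profile}
Let $W(t,k,\eta)=\widehat F(t^2k,t^{1/2}\eta)$, the Fourier transform of $\Gamma_1(t)$. We show that $W$ is close to $S(t)1$, the linear evolution of a point vortex.

\begin{lemma}\label{lem:W}
We have
\begin{equation}\label{Fbound}
|\widehat F(k,\eta)|\lesssim\min(1,\eta^2/|k|)\,e^{-c(|k|^{1/2}+|\eta|)} .
\end{equation}
Moreover, for $k\ne0$ and $t>0$,
\begin{equation}\label{Wduh}
W(t)=S_k(t)1+\int_0^tS_k(t-s)R(s)\dd s,
\end{equation}
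where
\begin{equation}\label{R}
\norm{R(s)}\lesssim\Big[\min\big(|k|^{\frac12}s^{-1},\,|k|^{\frac14}s^{-\frac34}\big)+k^2s^{-\frac14}\Big]e^{-c|k|^{1/2}s}.
\end{equation}
\end{lemma}

\begin{proof}
\emph{The bound.} Since $\theta^2=4ik$ is purely imaginary, the product expansions of $\cosh$ and $\sinh$ give $|\cosh\theta|\ge1$ and $|\sinh\theta|\ge|\theta|$. Also $|\cosh\theta|\gtrsim e^{c|\theta|}$. The expansions
\[
\frac{\tanh\theta}\theta=\sum_{n\ge1}\frac2{\theta^2+(n-\frac12)^2\pi^2},\qquad\frac{\coth\theta}\theta=\frac1{\theta^2}+\sum_{n\ge1}\frac2{\theta^2+n^2\pi^2}
\]
show that both quantities have real part at least $c/(1+|\theta|)$. Their difference is $(\theta\sinh\theta\cosh\theta)^{-1}$, which has modulus at most $|\theta|^{-2}$. The bracket in \eqref{F} is therefore bounded by
\[
\min(2,\eta^2/|\theta|^2)\,e^{-c\eta^2/(1+|\theta|)},
\]
and \eqref{Fbound} follows.

\emph{The limit equation.} We claim that
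\begin{equation}\label{Weq}
\p_tW=ik\big(W''-2\eta^{-2}W\big)-\eta^2W .
\end{equation}
We check this by the classical lens transform. Put $\vartheta=2t\sqrt{ik}$ and
\[
\alpha=\frac{t\tanh\vartheta}\vartheta,\qquad\beta=\frac{t\coth\vartheta}\vartheta,\qquad\kappa=\beta-\alpha,\qquad G(\zeta)=1-\int_0^1e^{-\zeta(1-r^2)}\dd r .
\]
Then $W=W_0\,G(\kappa\eta^2)$, with $W_0=(\cosh\vartheta)^{-1/2}e^{-\alpha\eta^2}$. Both $\alpha$ and $\beta$ solve $\dot X=1-4ikX^2$. It follows that $\p_tW_0=ikW_0''-\eta^2W_0$ and $\dot\kappa=-4ik\kappa(\kappa+2\alpha)$.

Integrating $\p_r(re^{-\zeta(1-r^2)})$ over $[0,1]$ gives $G_\zeta+(1+\frac1{2\zeta})G=1$. Differentiating, we obtain
\[
\zeta G_{\zeta\zeta}+\tfrac12G_\zeta-\tfrac1{2\zeta}G=-\zeta G_\zeta .
\]
Hence $g=G(\kappa\eta^2)$ satisfies, with $\zeta=\kappa\eta^2$,
\[
ik\big(g''-4\alpha\eta g'-2\eta^{-2}g\big)=-4ik(\kappa+2\alpha)\zeta G_\zeta=\p_tg .
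\]
This is equivalent to \eqref{Weq}.

\emph{The remainder.} By \eqref{Weq}, the Schwartz function $W(t,k,\cdot)$ solves \eqref{lin} with the forcing term
\[
R=-\frac{2ik^3}{\eta^2\rho^2}W+k^2W .
\]
By \eqref{Fbound},
\begin{equation}\label{Wbound}
\eta^{-2}|W(s)|\lesssim\min\big(\eta^{-2},(|k|s)^{-1}\big)e^{-c|k|^{1/2}s},\qquad\norm{W(s)}\lesssim s^{-\frac14}e^{-c|k|^{1/2}s}.
\end{equation}
The two entries of the minimum in \eqref{R} come from $\norm{\rho^{-2}}\lesssim|k|^{-3/2}$ and from $\rho^{-2}\le k^{-2}$, respectively.

Finally, let $s\to0$. Then $\alpha=O(s)$ and $\kappa=(4iks)^{-1}+O(s)$. By the Riemann--Lebesgue lemma, $W(s)\to1$ for every $\eta\ne0$. Since $W$ is bounded, $(W(s)-1)/\rho\to0$ in $L^2$. By \eqref{S2} we may pass to the limit in Duhamel's formula on $[s,t]$, and this gives \eqref{Wduh}.
\end{proof}

\begin{rmk}
By \eqref{Fbound}, $\widehat F\in L^1\cap L^2$ and $\widehat V\in L^1$. Both $F$ and $V$ are real, since $\widehat F(-\xi)=\overline{\widehat F(\xi)}$. We have $\widehat F(k,0)=0$ for $k\ne0$. On the other hand, the Riemann--Lebesgue lemma gives $\widehat F(k,\eta)\to e^{-\eta^2}$ as $k\to0$ for each $\eta\ne0$. Thus $\widehat F$ has no continuous extension to the origin, and $F\notin L^1$.
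\end{rmk}

\section{Global Nonlinear Stability}\label{sec:glob}
Set
\[
\cU(t)=\norm{\widehat u(t)}_{L^1}=\norm{w(t)}_{Z_3},\qquad \mathcal N=\widehat{u\cdot\nabla\omega}=i\xi\cdot\widehat{u\omega},
\]
and consider the integral equation
\begin{equation}\label{mild}
w(t)=S(t)w_0-\int_0^tS(t-s)\mathcal N(s)\dd s .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:glob}]
\emph{Step 1: reduction to \eqref{mild}.} Let $(\omega,u)$ be a solution on $[0,T]$. Then $\mathcal N\in L^1_tL^2$, and $\widehat u=i(\eta,-k)\rho^{-2}w$ away from $\xi=0$. On $\{k\ne0\}$, the function $w$ therefore solves \eqref{lin} with forcing $-\mathcal N$ in the sense of distributions. This equation contains no derivative in $k$, so it holds for almost every fixed $k$. Testing it against the Schwartz solutions $S_{-k}(t-s)\varphi$ of the adjoint equation gives \eqref{mild}. By Lemma~\ref{lem:ST}, $w/\rho\in L^2_tL^1$. The field $u$ differs from the inverse Fourier transform of $i(\eta,-k)\rho^{-2}w$ by a polynomial, which is zero because both vanish at infinity. Hence
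\[
\norm w_T:=\norm{\rho w}_{L^2(0,T;L^2)}+\norm{w/\rho}_{L^2(0,T;L^1)}<\infty .
\]
Conversely, if $w$ solves \eqref{mild} and $\norm w_T<\infty$, integration in $k$ of the equations at fixed $k$ shows that it defines a solution.

\emph{Step 2: local existence and uniqueness.} We have
\begin{equation}\label{bil}
\norm{\mathcal N}_{L^1(I;L^2)}\lesssim\norm\cU_{L^2(I)}\norm{\nabla\omega}_{L^2(I;L^2)} .
\end{equation}
By Lemma~\ref{lem:ST}, the bilinear term in \eqref{mild} is thus bounded for the norm $\norm\cdot_T$, uniformly in $T$. Moreover $\norm{S(\cdot)w_0}_T\to0$ as $T\to0$. The contraction principle gives a local solution. It is unique, because the norm of any solution is small on short intervals. Let $T^*$ be the maximal time of existence.

\emph{Step 3: a priori bounds.} For almost every $t$, the field $u$ is bounded and divergence free and $\omega\in H^1$. Hence $\int\omega\,u\cdot\nabla\omega=0$, and \eqref{energy} gives
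\begin{equation}\label{enstrophy}
\norm{\omega(t)}_{L^2}^2+2\int_s^t\norm{\nabla\omega}_{L^2}^2=\norm{\omega(s)}_{L^2}^2,\qquad0\le s\le t<T^* .
\end{equation}
Fix $s$, put $E=\norm{\omega(s)}_{L^2}$, and let $\varepsilon>0$ be a small absolute constant. By \eqref{enstrophy}, we can divide $[s,T^*)$ into at most $1+E^2/\varepsilon^2$ intervals on each of which $\norm{\nabla\omega}_{L^2_tL^2}\le\varepsilon$. Let $I$ be a compact subinterval of one of them. Lemma~\ref{lem:ST}, started at the left endpoint of $I$, and \eqref{bil} give
\[
\norm\cU_{L^2(I)}\le CE+C\varepsilon\norm\cU_{L^2(I)} .
\]
We choose $C\varepsilon\le\frac12$ and sum the squares over the partition. This yields
\[
\norm\cU_{L^2(s,T^*)}\lesssim E(1+E),\qquad\norm{\mathcal N}_{L^1(s,T^*;L^2)}\lesssim E^2(1+E).
\]

\emph{Step 4: conclusion.} If $T^*$ were finite, \eqref{mild} would show that $w(t)$ converges in $L^2$ as $t\to T^*$, and the solution could be continued. So $T^*=\infty$. A further application of Lemma~\ref{lem:ST} gives, for $\frac43<q<\infty$,
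\begin{equation}\label{tail}
\norm\cU_{L^q(s,\infty)}+\norm{\widehat u}_{L^{9/4}(s,\infty;L^{10/9}_kL^1_\eta)}\lesssim\norm{\omega(s)}_{L^2}\big(1+\norm{\omega(s)}_{L^2}\big)^2 .
\end{equation}
By \eqref{S1}, $S(t)\to0$ strongly in $L^2$ as $t\to\infty$. Since $\mathcal N\in L^1(0,\infty;L^2)$, dominated convergence in \eqref{mild} shows that $\norm{\omega(t)}_{L^2}\to0$.
\end{proof}

\section{Nonlinear Convergence to the Profile}\label{sec:asy}
The norms $Y_r$ are translation invariant, so Young's inequality gives
\begin{equation}\label{young}
\norm{\widehat{u\omega}}_{Y_r}\le\cU\norm w_{Y_r},\qquad1\le r\le\infty .
\end{equation}
We first show that slow decay rates pass from the linear flow to the nonlinear one.

\begin{lemma}\label{lem:prop}
Let $\omega$ be a solution on $[s,\infty)$, and let $0\le\gamma\le\frac25$ and $1\le r\le\infty$. Then
\[
\sup_{t>s}\,(t-s)^\gamma\norm{w(t)}_{Y_r}\le K_0\sup_{t>s}\,(t-s)^\gamma\norm{S(t-s)w(s)}_{Y_r},
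\]
where $K_0$ depends only on an upper bound for $\norm{\omega(s)}_{L^2}$. In particular, if $\norm{\omega(s)}_{L^2}\le1$, then
\begin{equation}\label{fast}
\norm{w(t)}_{Y_r}\lesssim(t-s)^{-2/r}\norm{w(s)}_{Y_\infty}.
\end{equation}
\end{lemma}

\begin{proof}
Regard $u$ as given and write $w=S(\cdot-s)w(s)+\cT w$, with $\cT$ linear. By \eqref{Y2} and \eqref{young},
\[
\norm{\cT f(t)}_{Y_r}\lesssim\int_s^t(t-\tau)^{-\frac12}\cU(\tau)\norm{f(\tau)}_{Y_r}\dd\tau .
\]
For any $\phi\ge0$ we have
\[
\int_s^t(t-\tau)^{-\frac12}(\tau-s)^{-\gamma}\phi(\tau)\dd\tau\lesssim(t-s)^{-\gamma}\big(\norm\phi_{L^{3/2}(s,t)}+\norm\phi_{L^3(s,t)}\big).
\]
Indeed, on the first half of $[s,t]$ we use the Cauchy--Schwarz inequality and $\gamma\le\frac25$. On the second half we use that $\tau^{-1/2}$ belongs to $L^{3/2}(0,1)$ and to $L^3(1,\infty)$.

Let $\Theta(t)=\int_s^t(\cU^{3/2}+\cU^3)$, which is bounded by \eqref{tail}. For $\Lambda\ge1$, the function $\phi(\tau)=\cU(\tau)e^{-\Lambda(\Theta(t)-\Theta(\tau))}$ has norm at most $\Lambda^{-1/3}$ in both $L^{3/2}(s,t)$ and $L^3(s,t)$. So, for a large absolute constant $\Lambda$, the operator $\cT$ has norm at most $\frac12$ with respect to
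\[
\sup_{t>s}e^{-\Lambda\Theta(t)}(t-s)^\gamma\norm{f(t)}_{Y_r}.
\]
The case $r=2$, $\gamma=0$ shows that $w=\sum_{n\ge0}\cT^n[S(\cdot-s)w(s)]$. Estimating this series in the general case gives the first claim, with $K_0=2e^{\Lambda\Theta(\infty)}$.

For \eqref{fast}, divide $[s,t]$ into five equal parts. On each part use \eqref{Y1} and the first claim, with $\gamma=\frac2{5r}$, to increase the reciprocal of the Lebesgue exponent by $\frac1{5r}$.
\end{proof}

Data in $L^1$ are handled by Kato's method \cite{Ka}.

\begin{prop}\label{prop:L1}
For $\omega_0\in L^1$ there is a unique $\omega$ that is a solution on every compact subinterval of $(0,\infty)$, satisfies \eqref{mild}, and obeys
\begin{equation}\label{kato}
\lim_{t\to0}\Big(t^{\frac14}\norm{w(t)}_{Y_\infty}+t^{\frac12}\cU(t)\Big)=0 .
\end{equation}
If $\omega_0\in L^1\cap L^2$, it is the solution of Theorem~\ref{thm:glob}.
\end{prop}

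\begin{proof}
Use as norm the supremum over $0<t\le T$ of the quantity in \eqref{kato}. By \eqref{Y2} and \eqref{Y4}, the norm of $S(t)w_0$ is at most $C\norm{\omega_0}_{L^1}$. It tends to $0$ with $T$ for Schwartz data, and hence for all $\omega_0\in L^1$. By \eqref{Y2}, \eqref{Y4} and \eqref{young}, the bilinear term is bounded uniformly in $T$, because
\[
\int_0^t(t-s)^{-\frac12}s^{-\frac34}\dd s=Ct^{-\frac14},\qquad\int_0^t(t-s)^{-\frac34}s^{-\frac34}\dd s=Ct^{-\frac12}.
\]
This gives existence and uniqueness on a short interval $(0,T]$. The second integral and \eqref{Y4} also give $\norm{\omega(t)}_{L^2}\lesssim t^{-1/2}$ there. For $t_0>0$ we thus have $u\omega\in L^\infty(t_0,T;L^2)$. By the regularity statement preceding \eqref{energy}, $\omega$ is a solution on $[t_0,T]$. Theorem~\ref{thm:glob} continues it uniquely.

Now let $\omega_0\in L^1\cap L^2$, and let $\omega$ be the solution of Theorem~\ref{thm:glob}. Lemma~\ref{lem:prop} gives $\norm{w(t)}_{Y_\infty}=O(t^{-1/4})$. Since $\cU\in L^5$, H\"older's inequality shows that the integral in \eqref{mild} is $O(t^{1/20})$ in $Y_\infty$ and $O(t^{-1/5})$ in $Z_3$. So \eqref{kato} holds.
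\end{proof}

In what follows, $\mathsf P$ denotes any quantity bounded by $C(1+\norm{\omega_0}_{L^1}+\norm{\omega_0}_{L^2})^N$ with absolute constants $C,N$.

\begin{prop}\label{prop:decay}
Let $\omega_0\in L^1$. There are $K,T_0\ge1$ such that
\begin{equation}\label{int}
\int_0^\infty\cU\norm w_{Y_\infty}\dd s\le K
\end{equation}
and, for $t\ge2T_0$, $1\le r\le\infty$ and $q\in\{\frac32,2,5\}$,
\begin{equation}\label{decay}
\norm{w(t)}_{Y_r}\le Kt^{-\frac14-\frac2r},\qquad\norm\cU_{L^q(t,\infty)}\le Kt^{-\frac54}.
\end{equation}
If also $\omega_0\in L^2$, one can take $K,T_0\le\mathsf P$.
\end{prop}

\begin{proof}
\emph{Step 1: decay.} By Theorem~\ref{thm:glob} there is $T_0\ge1$ with $\norm{\omega(T_0)}_{L^2}\le1$. Put
\[
X=\sup_{0<t\le T_0}t^{\frac14}\norm{w(t)}_{Y_\infty},\qquad B=\int_0^{T_0}\cU\norm w_{Y_\infty}\dd s,\qquad K_1=\norm{\omega_0}_{L^1}+X+B .
\]
These are finite by \eqref{kato}, \eqref{tail} and Lemma~\ref{lem:prop} with $\gamma=0$.

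For $T_0<t\le2T_0$, the $Y_\infty$ norm of $S(t-T_0)w(T_0)$ is at most $XT_0^{-1/4}$. For $t\ge2T_0$ we write
\[
S(t-T_0)w(T_0)=S(t)w_0-\int_0^{T_0}S(t-s)\mathcal N(s)\dd s,
\]
and bound this norm by $Ct^{-1/4}\norm{\omega_0}_{L^1}+Ct^{-1/2}B$. In both cases it is at most $CK_1(t-T_0)^{-1/4}$.

Apply Lemma~\ref{lem:prop} at $s=T_0$, where $K_0$ is an absolute constant. Using $\gamma=0$ for $t\le2T_0$ and $\gamma=\frac14$ for $t\ge2T_0$, we obtain
\[
\norm{w(t)}_{Y_\infty}\lesssim K_1t^{-\frac14}\qquad\text{for all }t>0 .
\]
The first bound in \eqref{decay} follows from \eqref{fast} with $s=t/2$. The second follows from \eqref{tail} and the case $r=2$.

The integral in \eqref{int} over $[T_0,2T_0]$ is at most $CK_1T_0^{1/4}$. Over $[\tau,2\tau]$, with $\tau\ge2T_0$, it is at most $CK_1^2\tau^{-1}$. A dyadic sum proves \eqref{int}. We can thus take $K=C(1+K_1)^2T_0$.

\emph{Step 2: polynomial bounds.} Let $\omega_0\in L^1\cap L^2$. By \eqref{mild}, \eqref{young} and Lemma~\ref{lem:Y},
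\[
\norm{\omega(t)}_{L^2}\lesssim t^{-\frac54}\norm{\omega_0}_{L^1}+\norm{\omega_0}_{L^2}\int_0^t(t-s)^{-\frac12}\cU(s)\dd s .
\]
Average over $t\in[T,2T]$ and use that the left side is nonincreasing. Since $\int_0^{2T}\cU\lesssim T^{1/3}\norm\cU_{L^{3/2}}$, we get
\[
\norm{\omega(2T)}_{L^2}\lesssim T^{-\frac54}\norm{\omega_0}_{L^1}+T^{-\frac16}\norm{\omega_0}_{L^2}\norm\cU_{L^{3/2}(0,\infty)}.
\]
By \eqref{tail}, we can therefore choose $T_0\le\mathsf P$.

To bound $X$, let $\cU_*(s)$ be the norm of $\widehat u(s)$ in $L^{10/9}_kL^1_\eta$. For $s\le T_0$, Young's inequality and interpolation give
\[
\norm{\widehat{u\omega}(s)}_{Y_\infty}\le\cU_*(s)\norm{w(s)}_{Y_{10}}\lesssim\cU_*(s)\norm{\omega_0}_{L^2}^{1/5}X^{4/5}s^{-1/5}.
\]
By H\"older's inequality, for $t\le T_0$,
\[
t^{\frac14}\int_0^t(t-s)^{-\frac12}s^{-\frac15}\cU_*(s)\dd s\lesssim t^{\frac14+\frac59-\frac7{10}}\norm{\cU_*}_{L^{9/4}}\le T_0\norm{\cU_*}_{L^{9/4}} .
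\]
Thus \eqref{mild} and \eqref{tail} give $X\le\mathsf P+\mathsf PX^{4/5}$. Since $X$ is finite, $X\le\mathsf P$. Finally, $B\lesssim XT_0^{1/4}\norm\cU_{L^2}\le\mathsf P$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:asy}]
Existence and uniqueness are given by Proposition~\ref{prop:L1}. Let $t\ge4T_0$ and $g_0=w_0-M$. Subtracting $M$ times \eqref{Wduh} from \eqref{mild}, we find
\[
w(t)-MW(t)=S(t/4)I_1-I_2-MI_3,
\]
where
\begin{gather*}
I_1=S(\tfrac{3t}4)g_0-\int_0^{t/2}S(\tfrac{3t}4-s)\big(\mathcal N+MR\big)(s)\dd s,\\
I_2=\int_{t/2}^tS(t-s)\mathcal N(s)\dd s,\qquad I_3=\int_{t/2}^tS(t-s)R(s)\dd s .
\end{gather*}

\emph{The term $I_1$.} Let $\varpi(\ell)=\sup_{|\xi|\le\ell}|g_0(\xi)|$. This function is bounded by $2\norm{\omega_0}_{L^1}$ and tends to $0$ with $\ell$. We apply \eqref{S2}, treating $|k|\ge1/t$ and $|k|\le1/t$ separately, and obtain
\[
t^{\frac14}\norm{S(\tfrac{3t}4)g_0}_{Y_\infty}\lesssim\epsilon(t):=e^{-c\sqrt t}\norm{\omega_0}_{L^1}+\Big(\int_\R\varpi\Big(\frac{1+|\eta|}{\sqrt t}\Big)^2\frac{\dd\eta}{1+\eta^2}\Big)^{1/2}.
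\]
By dominated convergence, $\epsilon(t)\to0$. If $A<\infty$, then $\varpi(\ell)\lesssim A\min(1,\ell)$, and so $\epsilon(t)\lesssim At^{-1/4}$.

By \eqref{Y2}, \eqref{young} and \eqref{int}, the contribution of $\mathcal N$ to $\norm{I_1}_{Y_\infty}$ is at most $CKt^{-1/2}$. The minimum in \eqref{R} is at most $|k|^{3/8}s^{-7/8}$. The contribution of $MR$ is therefore at most
\[
C|M|\sup_ke^{-c|k|^{1/2}t}\big(|k|^{\frac38}t^{\frac18}+k^2t^{\frac34}\big)\lesssim|M|t^{-\frac58}.
\]
By \eqref{Y3},
\[
t^{\sigma_j}\norm{S(t/4)I_1}_{Z_j}\lesssim\epsilon(t)+(K+|M|)t^{-\frac14},\qquad j=1,2,3 .
\]

\emph{The term $I_2$.} For $\frac12\le d\le\frac34$, the function $\tau^{-d}$ belongs to $L^{5/4}(0,1)$ and to $L^3(1,\infty)$. Hence \eqref{Y2}, \eqref{Y3}, \eqref{young} and \eqref{decay} give
\[
\norm{I_2}_{Z_j}\lesssim\int_{t/2}^t(t-s)^{-\frac12-\mu_j}\cU(s)\norm{w(s)}_{Y_{r_j}}\dd s\lesssim K^2t^{-\frac32-\frac2{r_j}} .
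\]
The three exponents are $-\frac52$, $-\frac72$ and $-\frac94$. So $\norm{I_2}_{Z_j}\lesssim K^2t^{-\sigma_j-1/4}$ in each case.

\emph{The term $I_3$.} For $s\ge1$, \eqref{R} gives $\norm{R(s)}\lesssim s^{-2}e^{-c|k|^{1/2}s}$. We apply \eqref{S1} and \eqref{S3} at fixed $k$, and then integrate in $s$ and $k$. For $j=1,2,3$ this yields the bounds $Ct^{-2}$, $Ct^{-13/4}$ and $Ct^{-11/4}$. So $\norm{I_3}_{Z_j}\lesssim t^{-\sigma_j-3/4}$.

\emph{Conclusion.} We have shown that, for $t\ge4T_0$ and $j=1,2,3$,
\begin{equation}\label{final}
t^{\sigma_j}\norm{w(t)-MW(t)}_{Z_j}\lesssim\epsilon(t)+(K^2+|M|)t^{-\frac14}.
\end{equation}
The cases $j=1,2$ control $\omega-M\Gamma_1$ in $L^2$ and $L^\infty$, and hence in every intermediate $L^p$. The case $j=3$ controls, in $L^\infty$, the difference between $u$ and $M$ times the velocity of $\Gamma_1$.

It remains to compare the velocity of $\Gamma_1$ with $v_1$, whose Fourier transform is $(iW/\eta,0)$. We have
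\[
\big|i(\eta,-k)\rho^{-2}-(i/\eta,0)\big|=\frac{|k|}{|\eta|\rho}\le\frac{|k|}{\eta^2}.
\]
By \eqref{Wbound}, the two fields differ in $L^\infty$ by at most
\[
C\int_\R|k|\,(|k|t)^{-\frac12}e^{-c|k|^{1/2}t}\dd k\lesssim t^{-\frac72}.
\]
Thus $\mathcal E(t)$ is bounded by a constant times the right side of \eqref{final}, and it tends to zero. If $A<\infty$, then $\epsilon(t)\lesssim At^{-1/4}$ and $K,T_0\le C(1+A)^N$. This gives the quantitative statement.
\end{proof}

\end{document}
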